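\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsthm,amsmath,amssymb}
\usepackage[margin=3cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\step}[1]{\par\smallskip\noindent{\em Step #1.}}
\newcommand{\ddiv}{\operatorname{div}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\sC}{\operatorname{sym}\operatorname{Curl}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\X}{\mathbb{X}}
\newcommand{\Sym}{\mathbb{S}}
\newcommand{\Sol}{\mathcal{L}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Elliptic regularity for $m$th-Laplace equations\\ on arbitrary convex domains}
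\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
This paper proves that the weak solution $u\in H^m_0(\Omega)$ to
$(-1)^m\Delta^m u=f\in H^{1-m}(\Omega)$ belongs to $H^{m+1}(\Omega)$ on every
bounded convex domain $\Omega\subseteq\R^n$, for all $m$ and $n$. The constant
in the estimate depends on $m$ and $n$ only. This extends Kadlec's theorem of
1964 from the Poisson problem to equations of any order. The proof combines a
nonlinear correction of a tangential test function near flat parts of the
boundary with a covering argument for edges and corners. As a consequence, the
Helmholtz decomposition for $m$th derivatives preserves $H^1$ regularity on
convex domains, and conforming and mixed finite element methods converge with
first order, with constants that do not deteriorate as the number of corners
grows or as angles approach $\pi$.
\end{abstract}

\noindent{\small\textbf{Keywords} $m$th-Laplace equation, polyharmonic equation,
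convex domain, elliptic regularity, Helmholtz decomposition, mixed FEM}

\noindent{\small\textbf{AMS subject classification} 31B30, 35B65, 35J40, 65N15, 65N30}

\section{Introduction}

The subject of this paper is the regularity of the weak solution
$u\in H^m_0(\Omega)$ to
\begin{equation}\label{e:pde}
 (-1)^m\Delta^m u=f
\end{equation}
on a bounded convex domain $\Omega\subseteq\R^n$. The main result,
Theorem~\ref{t:main} below, is the estimate
\begin{equation}\label{e:main}
 \|D^{m+1}u\|_{L^2(\Omega)}\le C(m,n)\,\|f\|_{H^{1-m}(\Omega)}
\end{equation}
for all $m\ge1$ and $n\ge2$. The boundary need be neither smooth nor
polyhedral, and the constant does not depend on the domain.

An estimate of this kind turns a best-approximation result into a convergence
rate. Conforming \cite{Zen70,HLW24}, non-conforming \cite{WX13}, and mixed
\cite{Sch16,Gal17} discretizations are available for equations of high order,
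and their first-order error bounds and duality arguments rest on
$u\in H^{m+1}(\Omega)$. The starting point of this paper is the method of
Schedensack \cite{Sch16}, which approximates $D^mu$ with piecewise constant and
piecewise affine functions for any $m$. It converges with first order provided
that both parts of a Helmholtz decomposition of the data lie in $H^1$.
Theorem~\ref{t:helmholtz} shows that, on convex domains, they inherit this
property from the data.

For $m=1$, \eqref{e:main} is the theorem of Kadlec \cite{Kad64}, see also
\cite[Chap.~3]{Gri85}. For $m\ge2$, the gain of one derivative is classical on
smooth domains \cite{ADN59}, and it follows on a fixed convex polygon or
polyhedron from the theory of corner singularities
\cite{Kon67,BR80,Dau88,KMR01}. The constants in those results depend on the
domain in a way that does not permit a passage to general convex sets. The
theory for Lipschitz domains \cite{PV95,AP98} is limited to a gain of half a
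derivative. The closest results on general convex domains are the boundedness
of $D^mu$ for smooth data, proved by Kozlov and Maz'ya \cite{KM01} for $n=2$
and by Mayboroda and Maz'ya \cite{MM08} for $m=2$. They do not concern
derivatives of order $m+1$. To my knowledge, no proof of $u\in H^{m+1}(\Omega)$
on general convex domains has been published for any $m\ge2$.

Kadlec's inequality bounds $D^{m+1}u$ by $D^{m-1}\Delta u$. For $m\ge2$,
however, the equation controls only the projection of the latter onto
$D^{m-1}H^{m-1}_0(\Omega)$. The proof closes this gap in two stages. Where the
boundary has a small slope $\eps$, the Laplacian $\Delta'u$ in the nearly
tangential directions violates the boundary conditions of a test function only
to second order in the slope. The defect is a nonlinear function of $D^mu$ with
Lipschitz constant $\mathcal O(\eps)$, and so it can be removed at a small cost,
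however large the curvature is. The remaining boundary points are edges and
corners. Those of codimension $j$ form a set of dimension at most $n-j$, and
the solution decays there slightly faster than this dimension requires. A
compactness argument makes this surplus uniform over all convex domains and
all scales.

The analysis of a single cone follows Kondrat'ev \cite{Kon67} and Kozlov,
Maz'ya, and Rossmann \cite{KMR01}; it is included for completeness and is not
claimed as new. The blow-up and covering arguments borrow from the regularity
theory of geometric variational problems \cite{Fed70,Sim97,CN13}.

Section~\ref{s:notation} fixes the notation and recalls known results, and
Section~\ref{s:tensor} provides two tools for tensor-valued functions.
Section~\ref{s:flat} treats flat parts of the boundary, while
Section~\ref{s:cones} treats edges and corners. Section~\ref{s:main} combines
the two and proves \eqref{e:main}. Section~\ref{s:fem} contains the
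applications to the Helmholtz decomposition and to finite element methods.

The usual notation for Lebesgue and Sobolev spaces applies, with $L^2$ scalar
product $(\bullet,\bullet)$ and $\|\bullet\|_G:=\|\bullet\|_{L^2(G)}$. Unless
stated otherwise, $A\lesssim B$ means $A\le CB$ with a constant $C$ that
depends only on $m$ and $n$.

\section{Notation}\label{s:notation}

This section introduces the weak formulation and lists the known results that
enter the proofs.

Let $B(x,r)$ be the open ball with centre $x$ and radius $r$, and set
$B_r:=B(0,r)$. Let $\X(k)$ denote the $k$-tensors over $\R^n$ with the
Euclidean norm and $\Sym(k)$ the symmetric ones. The derivative $D$ appends an
index, while $\ddiv$ and $\curl$ act on the last index, with
$(\curl w)_{\dots ij}:=\partial_iw_{\dots j}-\partial_jw_{\dots i}$.
Functions in $H^k_0(\Omega)$ are extended by zero, and $H^0_0:=L^2$.

The space $H^{1-m}(\Omega)$ carries the norm dual to
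$\|D^{m-1}\bullet\|_\Omega$ on $H^{m-1}_0(\Omega)$. By the Riesz theorem, $f$
is represented by some $F\in L^2(\Omega;\X(m-1))$ with
$\|F\|_\Omega=\|f\|_{H^{1-m}(\Omega)}$, and \eqref{e:pde} reads
\begin{equation}\label{e:weak}
 (D^mu,D^mv)=(F,D^{m-1}v)\qquad\text{for all }v\in H^m_0(\Omega).
\end{equation}

\begin{definition}[local solutions]
Let $\Omega\subseteq\R^n$ be open and convex, possibly empty or unbounded, and
let $G$ be an open ball or cube. Then $\Sol(\Omega,G)$ is the set of all
$u\in H^m(G)$ with $u=0$ a.e.\ in $G\setminus\Omega$ and $\Delta^mu=0$ in
$G\cap\Omega$.
\end{definition}

The \emph{normal cone} of a non-empty convex open set $\Omega$ at
$x\in\partial\Omega$ is
$\{\nu\in\R^n\mid (z-x)\cdot\nu\le0\text{ for all }z\in\Omega\}$. Let $j(x)$ be
its dimension. The normal cone contains no line, so two distinct unit normals
at $x$ imply $j(x)\ge2$. After a rotation, the open tangent cone
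$\bigcup_{r>0}(\Omega-x)/r$ has the form $K\times\R^{n-j(x)}$ with an open
convex cone $K\subseteq\R^{j(x)}$ whose closure contains no line.

In the following list, $U$ is a bounded convex domain.
\begin{itemize}
\item[(K1)] Any $v\in H^k(\R^n)$ that vanishes a.e.\ outside $U$ belongs to
 $H^k_0(U)$, as dilation and mollification show. Hence
 \begin{equation}\label{e:test}
  (D^mu,D^m(\eta u))=0\qquad\text{for all }u\in\Sol(\Omega,G),\ \eta\in C^\infty_c(G).
 \end{equation}
\item[(K2)] (Friedrichs) Let $G$ be a ball or cube of diameter $r$. If
 $v\in H^k(G)$, $k\le m$, vanishes on a ball in $G$ of radius $\gtrsim r$, then
 $\sum_{i\le k}r^{i-k}\|D^iv\|_G\lesssim\|D^kv\|_G$.
\item[(K3)] (Hardy, see \cite{MMP98}) Any $v\in H^1_0(U)$ satisfies
 $\|v/\dist(\bullet,\partial U)\|_U\le2\|Dv\|_U$.
\item[(K4)] (Kadlec, see \cite[Chap.~3]{Gri85}) If $\partial U$ is smooth and
 $w\in C^\infty(\overline U)$ vanishes on $\partial U$, then
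 $\|D^2w\|_U\le\|\Delta w\|_U$.
\item[(K5)] (\cite{ADN59,GGS10}) A weak solution to \eqref{e:pde} with smooth
 $f$ and zero Dirichlet data is smooth up to any smooth part of the boundary.
\item[(K6)] (Anderson and Klee \cite{AK52}, see \cite[Sect.~2.2]{Schn14}) The
 set of all $x\in\partial U$ with $j(x)\ge j$ has $\sigma$-finite
 $(n-j)$-dimensional Hausdorff measure. The statement is local and therefore
 holds for unbounded convex sets as well.
\end{itemize}
Sections~\ref{s:tensor}--\ref{s:main} assume $m\ge2$, since the case $m=1$ is
Kadlec's theorem.

\section{Results for tensor-valued functions}\label{s:tensor}

This section constructs two kinds of test functions. Let
$B_\ast:=B(e_n/2,1/16)$ and let $U$ be a convex domain with
$B_\ast\subseteq U\subseteq B_1$. Fix $\theta\in C^\infty_c(B_\ast)$ with
$\int\theta\,dx=1$. The Bogovski\u{\i} operators of \cite[Sect.~3]{CM10} for
$1$-forms, $2$-forms, and $n$-forms, here called $R$, $S$, and $T$, map
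$H^s_0(U)$ boundedly into $H^{s+1}_0(U)$ for $s=0,1,\dots$ They satisfy
\begin{equation}\label{e:bog}
 w=DRw+S\curl w\qquad\text{and}\qquad \ddiv Tq=q-\theta\int_Uq\,dx
\end{equation}
for $w\in H^1_0(U;\R^n)$ and $q\in L^2(U)$. The operators depend on $\theta$
but not on $U$, so their norms are bounded by those for $U=B_1$. They are
applied row-wise to tensors.

The first lemma is related to the inf-sup condition for the generalized Stokes
systems of \cite{Gal17}.

\begin{lemma}[correction of boundary values]\label{l:correct}
Let $1\le k\le m$, $y\in H^k(U)$, and $\Gamma\in H^1(U;\X(k-1))$ with
$D^{k-1}y-\Gamma\in H^1_0(U;\X(k-1))$. Then there exists $v\in H^k_0(U)$ with
$\|D^k(y-v)\|_U\lesssim\|D\Gamma\|_U$.
\end{lemma}

\begin{proof}
An induction over $s=1,\dots,k$ constructs $w_s\in H^s_0(U;\X(k-s))$ with
\begin{equation}\label{e:ws}
 \|D^sw_s-D^ky\|_U\lesssim\|D\Gamma\|_U .
\end{equation}
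The function $w_1:=D^{k-1}y-\Gamma$ satisfies \eqref{e:ws}. Suppose that $w_s$
is given for some $s<k$. Since $D^ky$ is symmetric, \eqref{e:ws} implies
$\|D^{s-1}\curl w_s\|_U\lesssim\|D\Gamma\|_U$. As $\curl w_s\in H^{s-1}_0(U)$,
this bounds its full $H^{s-1}$ norm. Set $w_{s+1}:=Rw_s\in H^{s+1}_0(U)$. Then
\eqref{e:bog} shows
\[
 \|D^{s+1}w_{s+1}-D^sw_s\|_U=\|D^sS\curl w_s\|_U\lesssim\|D\Gamma\|_U ,
\]
which proves \eqref{e:ws} for $s+1$. The assertion follows with $v:=w_k$.
\end{proof}

\begin{lemma}[iterated divergence]\label{l:div}
For $1\le k\le m$ and $q\in L^2(U)$ there exists $\Theta\in H^k_0(U;\X(k))$
with $\ddiv^k\Theta=q$ in $U\setminus B_\ast$ and
$\|\Theta\|_{H^k(U)}\lesssim\|q\|_U$.
\end{lemma}

\begin{proof}
Set $\Theta:=T^kq$. By \eqref{e:bog}, $\ddiv^k\Theta-q$ is a linear combination
of $\theta$ and its derivatives.
\end{proof}

\section{Regularity near flat parts of the boundary}\label{s:flat}

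This section proves a local version of \eqref{e:main} that requires a small
slope of the boundary but no bound on its curvature. Let $\Omega$ be a bounded
convex domain with $C^\infty$ boundary.

\begin{definition}[flat ball]
A ball $B$ is \emph{$\eps$-flat} if any two outer unit normals of $\Omega$ at
points of $B\cap\partial\Omega$ differ by at most $\eps$. This includes the
case $B\cap\partial\Omega=\emptyset$.
\end{definition}

\begin{theorem}[flat estimate]\label{t:flat}
There exists $0<\eps\le1/4$, depending only on $m$ and $n$, such that the
solution $u$ to \eqref{e:weak} with $F\in C^\infty_c(\Omega;\X(m-1))$ satisfies
on any $\eps$-flat ball $B(x,r)$
\[
 \|D^{m+1}u\|_{\Omega\cap B(x,r/16)}\lesssim
 \|F\|_{B(x,r)}+\sum_{k=0}^m r^{k-m-1}\|D^ku\|_{B(x,r)}.
\]
\end{theorem}

\begin{proof}
The proof has four steps. The hidden constants do not depend on $\eps\le1/4$.

\step{1} This step localizes the problem. After a similarity transformation,
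$B(x,r)=B_1$ and all outer unit normals on $B_1\cap\partial\Omega$ satisfy
$|\nu+e_n|\le\eps$. Assume that there exists $y\in\Omega\cap B_{1/16}$, since
otherwise there is nothing to prove. For any $z\in B_\ast$, these normals
satisfy $(z-y)\cdot\nu\le-3/8+5\eps/8<0$. If the segment from $y$ to $z$ met
$\partial\Omega$, the normal at that point would satisfy $(z-y)\cdot\nu>0$.
Hence $B_\ast\subseteq U:=\Omega\cap B_1$, and Section~\ref{s:tensor} applies.

Fix $\eta\in C^\infty_c(B_{1/4})$ with $\eta=1$ on $B_{1/16}$ and set
$\widetilde u:=\eta u$. This function is smooth on $\overline\Omega$ by (K5)
and vanishes on $B_\ast$. For $v\in C^\infty_c(U)$, the difference
$(D^m\widetilde u,D^mv)-(D^mu,D^m(\eta v))$ is a sum of terms
$\int c\,\partial^\alpha u\,\partial^\gamma v\,dx$ with $c$ determined by
$\eta$, $|\alpha|,|\gamma|\le m$, and $|\alpha|+|\gamma|\le2m-1$. Integrate by
parts once in the terms with $|\gamma|=m$. Together with \eqref{e:weak} and
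density, this gives, for $M:=\|F\|_U+\|u\|_{H^m(U)}$,
\begin{equation}\label{e:loc}
 |(D^{m-1}\Delta\widetilde u,D^{m-1}v)|\lesssim M\|D^{m-1}v\|_U
 \qquad\text{for all }v\in H^{m-1}_0(U).
\end{equation}
Abbreviate $\Delta':=\sum_{i<n}\partial_i^2$ and
\[
 X:=\|D^{m+1}\widetilde u\|_U,\qquad
 Y^2:=\sum_{i<n}\|D^m\partial_i\widetilde u\|_U^2 .
\]
It suffices to prove $X\lesssim M$.

\step{2} This step constructs a test function close to $\Delta'\widetilde u$.
On $B_1\cap\partial\Omega$, write $\nu=\nu_n(s,1)$ with $s\in\R^{n-1}$ and
$|s|\le2\eps$. Since $D^{m-1}\widetilde u$ vanishes on $\partial\Omega$, the
symmetric tensor $D^m\widetilde u$ is there a multiple of $\nu^{\otimes m}$.
Define on $\overline U$ the functions $a:=\partial_n^m\widetilde u$ and
$b:=(\partial_i\partial_n^{m-1}\widetilde u)_{i<n}$. Then
$D^m\widetilde u=a\,(s,1)^{\otimes m}$ on $B_1\cap\partial\Omega$, and so
\begin{equation}\label{e:trace}
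 b=as\quad\text{and}\quad
 D^{m-2}\Delta'\widetilde u=a\,|s|^2(s,1)^{\otimes(m-2)}
 \qquad\text{on }B_1\cap\partial\Omega .
\end{equation}
Fix $\chi\in C^\infty_c(\R^{n-1})$ with $\chi(s)=1$ for $|s|\le2$ and
$\chi(s)=0$ for $|s|\ge3$. Set
\[
 \phi(s):=\chi(s/\eps)\,|s|^2(s,1)^{\otimes(m-2)},\qquad
 \Phi(a,b):=\begin{cases}a\,\phi(b/a)&\text{if }a\ne0,\\0&\text{if }a=0.\end{cases}
\]
Then $|\phi|\lesssim\eps^2$ and $|D\phi|\lesssim\eps$. The map $\Phi$ is
continuous on $\R^n$ and smooth outside the origin. For $a\neq0$ and $s=b/a$,
its derivatives are $\partial_a\Phi=\phi(s)-D\phi(s)s$ and $D_b\Phi=D\phi(s)$.
Hence $\Phi$ has a Lipschitz constant $\lesssim\eps$, and $\Gamma:=\Phi(a,b)$
satisfies $\|D\Gamma\|_U\lesssim\eps X$.

The Lipschitz function $D^{m-2}\Delta'\widetilde u-\Gamma$ vanishes on
$B_1\cap\partial\Omega$ by \eqref{e:trace}, and it vanishes outside $B_{1/4}$.
It therefore belongs to $H^1_0(U)$. Lemma~\ref{l:correct} with $k=m-1$ provides
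$v\in H^{m-1}_0(U)$ with
\begin{equation}\label{e:v}
 \|D^{m-1}(\Delta'\widetilde u-v)\|_U\lesssim\eps X .
\end{equation}

\step{3} This step bounds $Y$. Each component $w$ of $D^{m-1}\widetilde u$
vanishes on $\partial\Omega$. Hence (K4) leads to
\[
 \sum_{i<n}\|D\partial_iw\|_\Omega^2
 \le\|D^2w\|_\Omega^2-\|\partial_n^2w\|_\Omega^2
 \le\|\Delta w\|_\Omega^2-\|\Delta w-\Delta'w\|_\Omega^2
 \le2(\Delta w,\Delta'w).
\]
The sum over all components, \eqref{e:loc}, and \eqref{e:v} give
\begin{equation}\label{e:Y}
 Y^2\le2(D^{m-1}\Delta\widetilde u,D^{m-1}v)
 +2(D^{m-1}\Delta\widetilde u,D^{m-1}(\Delta'\widetilde u-v))
 \lesssim MX+\eps X^2 .
\end{equation}

\step{4} The only derivative not controlled by $Y$ is
$q:=\partial_n^{m+1}\widetilde u$. Let $\Theta$ be the function from
Lemma~\ref{l:div} with $k=m-1$. Since $q$ vanishes on $B_\ast$,
\[
 \|q\|_U^2=\sum_{i_1,\dots,i_{m-1}}
 (q,\partial_{i_1}\cdots\partial_{i_{m-1}}\Theta_{i_1\dots i_{m-1}}).
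\]
Any $\vartheta\in H^1_0(U)$ and $i<n$ satisfy
$(q,\partial_i\vartheta)=(\partial_n^m\partial_i\widetilde u,\partial_n\vartheta)$.
Thus every term with an index smaller than $n$ is $\lesssim Y\|q\|_U$. The
remaining term is $(q,\partial_n^{m-1}\Theta_{n\dots n})$. It differs from
$(D^{m-1}\Delta\widetilde u,D^{m-1}\Theta_{n\dots n})$ by terms in which
$\widetilde u$ carries a derivative $\partial_i$ with $i<n$. By \eqref{e:loc},
it is $\lesssim(M+Y)\|q\|_U$. Altogether,
$X\lesssim\|q\|_U+Y\lesssim M+Y$. The combination with \eqref{e:Y} reads
\[
 X^2\le C(M^2+MX+\eps X^2)
\]
with $C=C(m,n)$. Since $X$ is finite, the choice $C\eps\le1/2$ proves
$X\lesssim M$.
\end{proof}

The number $\eps$ is fixed from now on, and \emph{flat} means $\eps$-flat.

\section{Decay at edges and corners}\label{s:cones}

The main result of this section is Theorem~\ref{t:decay} on the decay of local
solutions at boundary points with $j(x)\ge2$. It follows from a Liouville
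theorem on the tangent cone. Constants in this section may depend on the cone.

\subsection{The operator pencil}

Let $j\ge2$, let $\mathbb S^{j-1}$ be the unit sphere in $\R^j$, and let $K$ be
an open convex cone with vertex $0$ contained in the half-space
$K_+:=\{x_j>0\}$. Let $V(K)$ be the space of complex-valued
$\phi\in H^m(\mathbb S^{j-1})$ that vanish a.e.\ outside $K$. Its norm reads
$\|\phi\|_V^2:=\sum_\ell(1+\ell^2)^m\|\phi_\ell\|_{L^2}^2$, where $\phi_\ell$
is the component of $\phi$ in the spherical harmonics of degree $\ell$. For
$\zeta\in\mathbb C$, set
\[
 P_\ell(\zeta):=\prod_{k=0}^{m-1}(a_{\ell,k}^2-\zeta^2)
 \qquad\text{with}\qquad a_{\ell,k}:=\ell+j/2-m+2k ,
\]
and define $A(\zeta)$ from $V(K)$ into its antidual $V(K)^*$ by
\[
 \langle A(\zeta)\phi,\psi\rangle:=\sum_{\ell=0}^\infty P_\ell(\zeta)
 \int_{\mathbb S^{j-1}}\phi_\ell\,\overline{\psi_\ell}\,ds .
\]
An $m$-fold application of
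$-\Delta(r^\lambda\phi_\ell)=(\ell-\lambda)(\ell+\lambda+j-2)r^{\lambda-2}\phi_\ell$
shows
\[
 (-\Delta)^m(r^\lambda\phi_\ell)=P_\ell(\zeta)\,r^{\lambda-2m}\phi_\ell
 \qquad\text{for }\lambda=m-j/2+\zeta .
\]
Let $w\in H^m_{\rm loc}(\R^j\setminus\{0\})$ vanish outside $K$ and set
$z(t):=e^{(j/2-m)t}w(e^t\bullet)\in V(K)$. Then
\begin{equation}\label{e:ode}
 \Delta^mw=0\text{ in }K\quad\Longleftrightarrow\quad
 A(\partial_t)z=0\text{ as a $V(K)^*$-valued distribution on }\R .
\end{equation}
Indeed, the test functions $e^{(m-j/2)t}\kappa(t)\psi$ with
$\kappa\in C^\infty_c(\R)$ and $\psi\in V(K)$ are admissible by (K1).

\begin{lemma}[strip without eigenvalues]\label{l:pencil}
If $\overline K$ contains no line, there exists $0<\delta<1$ such that
$A(\zeta)^{-1}$ exists and is holomorphic and bounded for
$-\delta\le\re\zeta\le1+\delta$.
\end{lemma}

\begin{proof}
Write $\zeta=\beta+\mathrm i\tau$. For $|\beta|\le2$ it holds that
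$a_{\ell,k}^2-\zeta^2=\ell^2+\tau^2+\mathcal O(1+\ell+|\tau|)$. Hence
$\re P_\ell(\zeta)\ge(1+\ell^2)^m/2$ as soon as $\ell^2+\tau^2$ is large
enough. Thus $A(\zeta)$ is uniformly coercive for large $|\tau|$, and it is
always coercive up to an operator of finite rank. By the Fredholm alternative
and since invertibility is an open condition, it suffices to prove
$\langle A(\zeta)\phi,\phi\rangle\ne0$ for $0\le\beta\le1$ and
$0\neq\phi\in V(K)$.

\step{1} Let $\beta=0$. Then $P_\ell(\zeta)\ge0$ for all $\ell$ and
$P_\ell(\zeta)>0$ for $\ell\ge m$. If $\langle A(\zeta)\phi,\phi\rangle=0$,
then $\phi$ is a finite sum of spherical harmonics that vanishes on an open
set, so $\phi=0$. This argument also applies to $K_+$.

\step{2} Let $0<\beta\le1$ and $\tau\ne0$. For real $a$, the number
$a^2-\zeta^2=\overline{(a-\beta+\mathrm i\tau)}\,(a+\beta+\mathrm i\tau)$ is
non-zero and has the argument
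$-\int_{a-\beta}^{a+\beta}\tau/(s^2+\tau^2)\,ds$. The $m$ intervals
$(a_{\ell,k}-\beta,a_{\ell,k}+\beta)$ are disjoint, and
$\int_\R|\tau|/(s^2+\tau^2)\,ds=\pi$. Therefore
$\tau\operatorname{Im}P_\ell(\zeta)<0$ for every $\ell$, and
$\langle A(\zeta)\phi,\phi\rangle$ has a non-zero imaginary part.

\step{3} Let $\tau=0$. The form $A(\beta)$ is Hermitian, and its lowest
eigenvalue on the hemisphere,
\[
 \mu(\beta):=\min\{\langle A(\beta)\phi,\phi\rangle\mid
 \phi\in V(K_+),\ \|\phi\|_{L^2}=1\},
\]
depends continuously on $\beta$. Step~1 shows $\mu(0)>0$. Suppose that
$\mu(\beta)=0$ for some $0<\beta\le1$, and let $\phi$ be a minimizer. By
\eqref{e:ode}, $w:=r^\lambda\phi$ with $\lambda=m-j/2+\beta$ solves
$\Delta^mw=0$ in $K_+$. Since $\beta>0$, it belongs to $H^m_{\rm loc}(\R^j)$,
and (K5) shows that it is smooth in $\overline{K_+}$. Being homogeneous, $w$ is
a polynomial in $K_+$, and the boundary conditions make it divisible by
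$x_j^m$. Hence $\lambda\ge m$, which forces $j=2$ and $\beta=1$.

It follows that $\mu>0$ on $[0,1)$ and $\mu(1)\ge0$. If $\mu(1)=0$, then no
minimizer vanishes on an open subset of the upper hemisphere, whereas every
$\phi\in V(K)$ does. Thus $\langle A(\beta)\phi,\phi\rangle>0$ for
$0\le\beta\le1$ and $0\ne\phi\in V(K)$.
\end{proof}

\begin{lemma}[Liouville theorem]\label{l:liouville}
Let $K$ and $\delta$ be as in Lemma~\ref{l:pencil} with $2\le j\le n$. Suppose
that, for all $R\ge1$,
\[
 u\in\Sol(K\times\R^{n-j},B_R)\qquad\text{and}\qquad
 \|D^mu\|_{B_R}^2\le CR^{n-j+2+\delta}.
\]
Then $u=0$.
\end{lemma}

\begin{proof}
\step{1} This step reduces the assertion to $n=j$. For
$v\in\Sol(K\times\R^{n-j},B_{2R})$, \eqref{e:test} with the $2m$th power of a
cut-off function and (K2) give the Caccioppoli inequality
$\|D^mv\|_{B_R}\lesssim R^{-1}\|D^{m-1}v\|_{B_{2R}}$. Apply it to difference
quotients in the variables $y\in\R^{n-j}$. This shows that each derivative
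$\partial_y^\alpha u$ is again a solution, with
$\|D^m\partial_y^\alpha u\|_{B_R}^2\le C_\alpha R^{n-j+2+\delta-2|\alpha|}$ for
$R\ge1$. Hence $\partial_y^\alpha u=0$ for large $|\alpha|$. If $u\ne0$, let
$w$ be a non-zero derivative $\partial^\alpha_yu$ with maximal $|\alpha|$. It
does not depend on $y$. As a function on $\R^j$, it solves $\Delta^mw=0$ in $K$
and satisfies $\|D^mw\|_{B_R}^2\le C'R^{2+\delta}$ for $R\ge1$.

\step{2} Let $z$ correspond to $w$ as in \eqref{e:ode}. Scaling and (K2) give
\[
 \int_{t-1}^t\|z(s)\|_V^2\,ds\lesssim\|D^mw\|_{B_{e^t}}^2
 \le C'(1+e^{(2+\delta)t}).
\]
It suffices to show that all mollifications of $z$ in $t$ vanish. So assume
that $z$ is smooth and that each of its derivatives is
$\mathcal O(1+e^{(1+\delta/2)t})$ in $V(K)$. Let $\chi\in C^\infty(\R)$ equal
$0$ for $t<0$ and $1$ for $t>1$. Then
\[
 g:=A(\partial_t)(\chi z)=-A(\partial_t)((1-\chi)z)
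\]
is smooth with compact support. Its Laplace transform
$\widehat g(\zeta):=\int_\R e^{-\zeta t}g(t)\,dt$ is entire and decays rapidly
in vertical strips. The transform of $\chi z$ equals $A^{-1}\widehat g$ on the
line $\re\zeta=1+\delta$, and that of $(1-\chi)z$ equals $-A^{-1}\widehat g$ on
the line $\re\zeta=-\delta$. The inversion formula, Lemma~\ref{l:pencil}, and
Cauchy's theorem lead to
\[
 z(t)=\frac1{2\pi\mathrm i}\Big(\int_{\re\zeta=1+\delta}-\int_{\re\zeta=-\delta}\Big)
 e^{\zeta t}A(\zeta)^{-1}\widehat g(\zeta)\,d\zeta=0 .
\]
Hence $w=0$, which is a contradiction.
\end{proof}

\subsection{Compactness and decay}

A sequence of non-empty convex open sets $\Omega_k$ is said to converge to the
closed convex set $\mathcal C$ if
$\dist(\bullet,\Omega_k)\to\dist(\bullet,\mathcal C)$ locally uniformly. If all
$\Omega_k$ meet a fixed bounded set, a subsequence converges. Compact sets
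disjoint from $\mathcal C$ are eventually disjoint from $\Omega_k$. By
convexity, compact subsets of the interior of $\mathcal C$ are eventually
contained in $\Omega_k$.

\begin{lemma}[compactness]\label{l:compact}
Let $\Omega_k$ converge to $\mathcal C$ with interior $\Omega_\infty$, possibly
empty. If $u_k\in\Sol(\Omega_k,G)$ is bounded in $H^m(G)$, then a subsequence
converges strongly in $H^m_{\rm loc}(G)$ to some $u\in\Sol(\Omega_\infty,G)$.
\end{lemma}

\begin{proof}
A subsequence converges weakly in $H^m(G)$ and strongly in $H^{m-1}(G)$ to some
$u$. The above properties and the fact that $\partial\mathcal C$ is a null set
show $u\in\Sol(\Omega_\infty,G)$. For $0\le\eta\in C^\infty_c(G)$,
\eqref{e:test} gives
\[
 \int_G\eta|D^mu_k|^2\,dx=-\big(D^mu_k,\,D^m(\eta u_k)-\eta D^mu_k\big),
\]
and the same identity holds for $u$. The second factor on the right-hand side
contains derivatives of order at most $m-1$ and so converges strongly. Hence
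the weighted norms converge, which proves strong convergence.
\end{proof}

\begin{theorem}[decay]\label{t:decay}
Let $\Omega$ be open and convex, let $x\in\partial\Omega$ with $j:=j(x)\ge2$,
and let $u\in\Sol(\Omega,B(x,r_0))$. Then there exist $\delta>0$ and $C<\infty$
with
\[
 \|D^mu\|_{B(x,r)}^2\le C\,r^{n-j+2+\delta}\qquad\text{for all }0<r\le r_0 .
\]
\end{theorem}

\begin{proof}
Choose coordinates in which the tangent cone at $x$ is $K\times\R^{n-j}$ with
$K\subseteq K_+$. Let $\delta$ be the number from Lemma~\ref{l:pencil} and set
$\kappa:=n-j+2+\delta$. Suppose that $r^{-\kappa}\|D^mu\|_{B(x,r)}^2$ is
unbounded, and let $r_k$ maximize it over $[1/k,r_0]$. Then $r_k\to0$. Define
$u_k:=c_ku(x+r_k\bullet)$ with $c_k$ such that $\|D^mu_k\|_{B_1}=1$. The choice
of $r_k$ implies
\[
 \|D^mu_k\|_{B_R}^2\le R^\kappa\qquad\text{for }1\le R\le r_0/r_k .
\]
The sets $(\Omega-x)/r_k$ converge to the closure of the tangent cone. By (K2),
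Lemma~\ref{l:compact}, and a diagonal argument, a subsequence of $(u_k)$
converges in $H^m_{\rm loc}(\R^n)$. Its limit is non-zero and satisfies the
assumptions of Lemma~\ref{l:liouville}, which is a contradiction.
\end{proof}

\section{Regularity on convex domains}\label{s:main}

This section proves the main result.

\begin{theorem}[$H^{m+1}$ regularity]\label{t:main}
For any $m\ge1$ and $n\ge2$ there exists a constant $C(m,n)$ with the following
property. For every bounded convex domain $\Omega\subseteq\R^n$ and every
$f\in H^{1-m}(\Omega)$, the solution $u\in H^m_0(\Omega)$ to \eqref{e:pde}
belongs to $H^{m+1}(\Omega)$ and satisfies
\[
 \|D^{m+1}u\|_\Omega\le C(m,n)\,\|f\|_{H^{1-m}(\Omega)} .
\]
In particular,
$\Delta^m:H^{m+1}(\Omega)\cap H^m_0(\Omega)\to H^{1-m}(\Omega)$ is an
isomorphism.
\end{theorem}

Theorem~\ref{t:flat} bounds $\|D^{m+1}u\|_\Omega^2$ by a sum of scaled energies
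over those dyadic cubes near which the boundary is not flat.
Subsection~\ref{ss:reduction} proves a uniform reduction property for these
energies, and Subsection~\ref{ss:proof} sums them.

\subsection{Reduction property}\label{ss:reduction}

Let $\Omega$ be a bounded convex domain with $C^\infty$ boundary, and define
\[
 \rho(x):=\sup\{r>0\mid B(x,r)\text{ is flat}\}\qquad\text{for }x\in\R^n .
\]
Balls contained in a flat ball are flat, so $\rho$ has Lipschitz constant $1$.
Moreover, $\inf\rho>0$, $\rho\ge\dist(\bullet,\partial\Omega)$, and
$\rho\le\diam\Omega$ in $\Omega$.

For a closed axis-parallel cube $Q$ with side length $\ell_Q$, let $5Q$ be the
open concentric cube with side length $5\ell_Q$, and set
\[
 e(u,Q):=\ell_Q^{-2}\,\|D^mu\|_{5Q}^2 .
\]
The dyadic subcubes of $Q$ of generation $N$ have side length $2^{-N}\ell_Q$.
The cube $Q$ is called \emph{rough} if $\min_Q\rho\le\ell_Q$. A cube that
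contains a rough cube is rough. If $Q$ is rough, some point of $\partial\Omega$
has distance at most $\ell_Q$ from $Q$. By convexity, $5Q\setminus\Omega$ then
contains a ball of radius $\ell_Q/2$, so that (K2) applies on $5Q$.

\begin{theorem}[reduction]\label{t:reduction}
There exists $N=N(m,n)$ such that, for every $\Omega$ as above, every rough
cube $Q$, and every $u\in\Sol(\Omega,5Q)$, there is a set $\mathcal S$ of
dyadic subcubes of $Q$ of generations $1,\dots,N$ with the following
properties.
\begin{itemize}
\item[(i)] Every rough subcube of generation $N$ is contained in a cube of
 $\mathcal S$.
\item[(ii)] $\sum_{Q'\in\mathcal S}e(u,Q')\le e(u,Q)/4$.
\end{itemize}
\end{theorem}

\begin{proof}
Assume for contradiction that, for every $N$, there is a counterexample
$(\Omega_N,u_N)$, and let $\rho_N$ belong to $\Omega_N$. After scaling,
$Q=[0,1]^n$ and $e(u_N,Q)=1$.

\step{1} By (K2), $(u_N)$ is bounded in $H^m(5Q)$. Along a subsequence,
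$\Omega_N$ converges to a closed convex set $\mathcal C$ with interior
$\Omega_\infty$, and Lemma~\ref{l:compact} gives
$u_N\to u\in\Sol(\Omega_\infty,5Q)$ in $H^m_{\rm loc}(5Q)$. For any proper
dyadic subcube $Q'$, the closure of $5Q'$ is contained in $5Q$. Therefore
\begin{equation}\label{e:conv}
 e(u_N,Q')\to e(u,Q') .
\end{equation}
If $\Omega_\infty=\emptyset$, then $u=0$, and the $2^n$ subcubes of generation
$1$ satisfy (i) and (ii) for large $N$. Hence $\Omega_\infty\ne\emptyset$.

\step{2} Set $E_N:=\{x\in Q\mid\rho_N(x)\le2^{-N}\}$. Let $\Sigma$ be the
compact set of all limits of points $x_N\in E_N$ along further subsequences.
Any open set that contains $\Sigma$ contains $E_N$ for all large $N$.

Let $x_N\to x\in\Sigma$. Since $B(x_N,2^{1-N})$ is not flat, it contains two
points of $\partial\Omega_N$ whose unit normals differ by more than $\eps$. The
corresponding supporting half-spaces pass to the limit. Hence
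$x\in\partial\Omega_\infty$, and $\Omega_\infty$ has two distinct unit normals
at $x$. This shows $j(x)\ge2$ on $\Sigma$.

\step{3} This step covers $\Sigma$ by balls of small total energy. For
$2\le j\le n$ and $i\in\mathbb N$, let $\Sigma_{j,i}$ be the set of all
$x\in\Sigma$ with $j(x)=j$ and
\[
 \|D^mu\|_{B(x,r)}^2\le i\,r^{n-j+2+1/i}\qquad\text{for all }0<r\le1/i .
\]
By Theorem~\ref{t:decay}, these countably many sets cover $\Sigma$. By (K6),
the $(n-j+1/i)$-dimensional Hausdorff measure of $\Sigma_{j,i}$ vanishes. So
$\Sigma_{j,i}$ is covered by open balls with centres in $\Sigma_{j,i}$ and
radii $r\le1/(7\sqrt n\,i)$ for which $\sum r^{n-j+1/i}$ is as small as
desired. Since $\Sigma$ is compact, there are finitely many balls $B(x_k,r_k)$
with $r_k\le1/(7\sqrt n)$ that cover $\Sigma$ and satisfy
\begin{equation}\label{e:cover}
 \sum_kr_k^{-2}\,\|D^mu\|_{B(x_k,7\sqrt n\,r_k)}^2\le4^{-n}/8 .
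\end{equation}

\step{4} Let $\mathcal S$ consist of all dyadic subcubes $Q'$ of $Q$ that, for
some $k$, meet $B(x_k,r_k)$ and satisfy $r_k\le\ell_{Q'}<2r_k$. There are at
most $4^n$ of them for each $k$, and they satisfy
$5Q'\subseteq B(x_k,7\sqrt n\,r_k)$. Hence \eqref{e:cover} gives
$\sum_{Q'\in\mathcal S}e(u,Q')\le1/8$, and \eqref{e:conv} proves (ii) for $u_N$
and large $N$.

For large $N$, all cubes of $\mathcal S$ have generation at most $N$, and the
balls $B(x_k,r_k)$ cover $E_N$. A rough subcube of generation $N$ contains a
point of $E_N$ and so meets some $B(x_k,r_k)$. Its ancestor with side length in
$[r_k,2r_k)$ belongs to $\mathcal S$. This proves (i) and yields the
contradiction.
\end{proof}

\subsection{Proof of Theorem~\ref{t:main}}\label{ss:proof}

Steps 1--3 assume that $\partial\Omega$ is smooth and that
$F\in C^\infty_c(\Omega;\X(m-1))$. Let $Q_0\supseteq\Omega$ be a closed cube
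with side length $\diam\Omega$, and let $\mathcal R$ be the set of its rough
dyadic subcubes. This set contains $Q_0$ and is finite because $\inf\rho>0$.

\step{1} This step proves
\begin{equation}\label{e:step1}
 \|D^{m+1}u\|_\Omega^2\lesssim\|F\|_\Omega^2+\sum_{Q\in\mathcal R}e(u,Q).
\end{equation}
Vitali's covering lemma provides points $x_i\in\Omega$ such that the balls
$B(x_i,\rho(x_i)/160)$ are disjoint and the balls $B(x_i,\rho(x_i)/32)$ cover
$\Omega$. On the flat ball $B(x_i,\rho(x_i)/2)$, the function $\rho$ lies
between $\rho(x_i)/2$ and $3\rho(x_i)/2$. Hence these balls have bounded
overlap, and Theorem~\ref{t:flat} gives
\[
 \|D^{m+1}u\|_\Omega^2\lesssim\|F\|_\Omega^2
 +\sum_{k=0}^m\|\rho^{k-m-1}D^ku\|_\Omega^2 .
\]
Every $x\in\Omega$ lies in a dyadic cube $Q$ with $\rho(x)\le\ell_Q<2\rho(x)$,
and this cube is rough. The last sum is therefore
$\lesssim\sum_{Q\in\mathcal R}\sum_{k\le m}\ell_Q^{2(k-m-1)}\|D^ku\|_Q^2$, and
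(K2) on $5Q$ proves \eqref{e:step1}.

\step{2} This step includes the right-hand side in the reduction property. Set
$d:=\dist(\bullet,\partial\Omega)$ and
$b(Q):=\ell_Q^{-2}\|dF\|_{\Omega\cap5Q}^2$. If $x\in5Q$ and $Q$ is rough, then
$d(x)\lesssim\ell_Q$. Each $x$ lies in $5Q$ for a bounded number of cubes of
each generation. A geometric series therefore shows
\begin{equation}\label{e:b}
 \sum_{Q\in\mathcal R}b(Q)\lesssim\|F\|_\Omega^2 .
\end{equation}
For $Q\in\mathcal R$, let $u_2\in H^m_0(\Omega\cap5Q)$ solve \eqref{e:weak} on
the convex domain $\Omega\cap5Q$. Then $u_1:=u-u_2$ belongs to
$\Sol(\Omega,5Q)$, and orthogonality gives $e(u_1,Q)\le e(u,Q)$. The distance
to the boundary of $\Omega\cap5Q$ is at most $d$. Hence (K3), applied to
$D^{m-1}u_2$, leads to
\[
 \|D^mu_2\|_{5Q}^2=(F,D^{m-1}u_2)\le2\|dF\|_{\Omega\cap5Q}\|D^mu_2\|_{5Q},
\]
and so $e(u_2,Q)\le4b(Q)$. Let $\mathcal S(Q)$ be the set from
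Theorem~\ref{t:reduction} for $u_1$. Discard the cubes that are not rough or
not maximal in this set; this preserves (i) and (ii). Since $N$ depends only on
$m$ and $n$, the triangle inequality gives
\begin{equation}\label{e:red}
 \sum_{Q'\in\mathcal S(Q)}e(u,Q')\le\tfrac12\,e(u,Q)+Cb(Q)
 \qquad\text{with }C=C(m,n).
\end{equation}

\step{3} Let $\mathcal S_\ast\subseteq\mathcal R$ be the smallest set that
contains $Q_0$ and contains $\mathcal S(Q)$ whenever it contains $Q$. The sum
of \eqref{e:red} over the finite set $\mathcal S_\ast$ and \eqref{e:b} imply
\[
 \sum_{Q\in\mathcal S_\ast}e(u,Q)\le2e(u,Q_0)+2C\sum_{Q\in\mathcal R}b(Q)
 \lesssim\|F\|_\Omega^2 .
\]
Here, $e(u,Q_0)\le4\|F\|_\Omega^2$ follows from \eqref{e:weak} and (K3).

Given $Q'\in\mathcal R$, let $Q$ be the smallest cube in $\mathcal S_\ast$ that
contains $Q'$. The generation of $Q'$ in $Q$ is less than $N$. Otherwise the
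ancestor of $Q'$ of generation $N$, which is rough, would lie in a cube of
$\mathcal S(Q)$ by (i). Hence $e(u,Q')\le4^Ne(u,Q)$, and each $Q$ arises from
at most $2^{nN}$ cubes $Q'$. This proves
$\sum_{Q'\in\mathcal R}e(u,Q')\lesssim\|F\|_\Omega^2$, and \eqref{e:step1}
gives $\|D^{m+1}u\|_\Omega\lesssim\|F\|_\Omega$.

\step{4} Let $\Omega$ and $F$ be general. Exhaust $\Omega$ by an increasing
sequence of smooth convex domains $\Omega_k$, and choose
$F_k\in C^\infty_c(\Omega_k;\X(m-1))$ with $F_k\to F$ in $L^2(\Omega)$. Since
$\bigcup_kH^m_0(\Omega_k)$ is dense in $H^m_0(\Omega)$, the corresponding
solutions $u_k$ converge to $u$ in $H^m_0(\Omega)$. Step~3 gives
$\|D^{m+1}u_k\|_{\Omega_k}\le C(m,n)\|F_k\|_{\Omega}$. Weak lower
semicontinuity on each $\Omega_i$ and the limit $i\to\infty$ conclude the
proof. \qed

\begin{remark}[scope]
No larger gain than one derivative holds on all convex domains; for $m=1,2$
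this is seen from polygons with an angle close to $\pi$ \cite{Gri85,BR80}. The
compactness arguments give no explicit value of $C(m,n)$.
Lemma~\ref{l:pencil} uses the product form of $P_\ell$, and no claim is made
for other operators of order $2m$ or about the boundedness of $D^mu$.
\end{remark}

\section{Helmholtz decomposition and discretization}\label{s:fem}

This section applies Theorem~\ref{t:main} for any $m\ge1$. On a single fixed
polygon or polyhedron, the rates below also follow from the theory of corner
singularities. The new feature is their uniformity in the domain, which is
needed whenever the polytope changes with the mesh.

\subsection{Regularity of the Helmholtz decomposition}

\begin{theorem}[regular Helmholtz decomposition]\label{t:helmholtz}
Let $\Omega\subseteq\R^n$ be a bounded convex domain. Given
$\varphi\in H^1(\Omega;\Sym(m))$, let $\varphi=D^mu+\tau$ be the
$L^2$-orthogonal decomposition with $u\in H^m_0(\Omega)$ and $\ddiv^m\tau=0$.
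Then both parts belong to $H^1(\Omega;\Sym(m))$ and
\[
 \|D^{m+1}u\|_\Omega+\|D\tau\|_\Omega\lesssim\|D\varphi\|_\Omega .
\]
\end{theorem}

\begin{proof}
The function $u$ solves \eqref{e:weak} with $F=-\ddiv\varphi$.
\end{proof}

\subsection{Conforming methods on inscribed domains}

Let $\Omega\subseteq\R^n$ be convex with $0\in\Omega$ and $\diam\Omega=1$. For
$0<h\le1/2$, let $\Omega_h$ be a convex domain with
$(1-h^2)\Omega\subseteq\Omega_h\subseteq\Omega$, for instance a polytope. Let
$V_h\subseteq H^m_0(\Omega_h)$ be finite-dimensional with
\[
 \min_{v_h\in V_h}\|D^m(v-v_h)\|_{\Omega_h}\le C_ah\|D^{m+1}v\|_{\Omega_h}
 \qquad\text{for all }v\in H^{m+1}(\Omega_h)\cap H^m_0(\Omega_h).
\]

\begin{theorem}[conforming methods]
The Galerkin approximation $u_h\in V_h$ of the solution $u$ to \eqref{e:pde}
on $\Omega$ satisfies
\begin{align*}
 \|D^m(u-u_h)\|_\Omega&\lesssim(1+C_a)\,h\,\|f\|_{H^{1-m}(\Omega)},\\
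 \|D^{m-1}(u-u_h)\|_\Omega&\lesssim(1+C_a)^2h^2\,\|f\|_{H^{1-m}(\Omega)} .
\end{align*}
\end{theorem}

\begin{proof}
The dilation $w:=u(\bullet/(1-h^2))$ belongs to $H^m_0(\Omega_h)$ and satisfies
$\|D^{m-1}(u-w)\|_\Omega\lesssim h^2\|D^mu\|_\Omega$. As in \cite{Sav98}, a
comparison of energies with \eqref{e:weak} and
$\|D^mu\|_\Omega\le2\|F\|_\Omega$ gives
\[
 \|D^m(u-w)\|_\Omega^2=\|D^mw\|_\Omega^2-\|D^mu\|_\Omega^2+2(F,D^{m-1}(u-w))
 \lesssim h^2\|F\|_\Omega^2 .
\]
The solution $\widehat u$ to \eqref{e:weak} on $\Omega_h$ is the best
approximation of $u$ in $H^m_0(\Omega_h)$, so
$\|D^m(u-\widehat u)\|_\Omega\lesssim h\|F\|_\Omega$. Theorem~\ref{t:main} on
$\Omega_h$ gives $\|D^{m+1}\widehat u\|_{\Omega_h}\lesssim\|F\|_\Omega$, and
C\'ea's lemma proves the first estimate.

Let $z$ solve \eqref{e:weak} on $\Omega$ with $F$ replaced by
$D^{m-1}(u-u_h)$, and let $z_h\in V_h$ be its Galerkin approximation. Then
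$\|D^{m-1}(u-u_h)\|_\Omega^2=(D^m(z-z_h),D^m(u-u_h))$. The first estimate,
applied to both factors, proves the second.
\end{proof}

\subsection{Mixed methods of arbitrary polynomial degree}

Let $\Omega\subseteq\R^2$ be a convex polygon with $\diam\Omega=1$. The Curl of
a tensor field is its derivative with the last index rotated by $\pi/2$, and
$\sC$ is the symmetric part of the Curl. Among the functions in
$H^1(\Omega;\Sym(m-1))$ with vanishing mean, let $Z$ be the kernel of $\sC$ and
let $Y$ be its orthogonal complement with respect to $(D\bullet,D\bullet)$. By
\cite[Thms.~3.1 and~3.2]{Sch16}, there exists $C_K$ with
\begin{equation}\label{e:korn}
\begin{aligned}
 \|D\gamma\|_\Omega&\le C_K(\|\sC\gamma\|_\Omega+\|\gamma\|_\Omega)
 &&\text{for all }\gamma\in H^1(\Omega;\Sym(m-1)),\\
 \|D\gamma\|_\Omega&\le C_K\|\sC\gamma\|_\Omega&&\text{for all }\gamma\in Y.
\end{aligned}
\end{equation}
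The symbol of $\sC$ is injective at every non-zero complex frequency. Smith's
representation formula \cite{Smi70} therefore bounds $C_K$ in terms of $m$ and
the inradius of $\Omega$.

Let $\varphi\in H^1(\Omega;\Sym(m))$ satisfy $(-1)^m\ddiv^m\varphi=f$. By
\cite[Rem.~4.3 and Thm.~4.4]{Sch16}, it has the orthogonal decomposition
$\varphi=D^mu+\sC\alpha$, where $u$ solves \eqref{e:pde} and $\alpha\in Y$.
Given a triangulation $\mathcal T$ with maximal mesh-size $h$ and a degree
$k\ge0$, set $X_h:=P_k(\mathcal T;\Sym(m))$ and
$Y_h:=P_{k+1}(\mathcal T;\Sym(m-1))\cap Y$. The method of \cite{Sch16} computes
$(\sigma_h,\alpha_h)\in X_h\times Y_h$ with
\begin{equation}\label{e:mixed}
\begin{aligned}
 (\sigma_h,\tau_h)+(\tau_h,\sC\alpha_h)&=(\varphi,\tau_h)&&\text{for all }\tau_h\in X_h,\\
 (\sigma_h,\sC\beta_h)&=0&&\text{for all }\beta_h\in Y_h .
\end{aligned}
\end{equation}

\begin{theorem}[first-order convergence]
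The solution to \eqref{e:mixed} satisfies
\[
 \|D^mu-\sigma_h\|_\Omega+\|\sC(\alpha-\alpha_h)\|_\Omega
 \le C\,h\,\|\varphi\|_{H^1(\Omega)}
\]
with a constant $C$ that depends only on $m$, $C_K$, and the smallest angle in
$\mathcal T$.
\end{theorem}

\begin{proof}
The hidden constants in this proof may depend on these three quantities.

\step{1} Let $\gamma$ and $\sC\gamma$ belong to $H^1$. Approximate $\gamma$ by
dilation and mollification, and apply the first inequality of \eqref{e:korn} to
the partial derivatives. This shows $\gamma\in H^2$ and
$\|D^2\gamma\|_\Omega\lesssim\|D\sC\gamma\|_\Omega+\|D\gamma\|_\Omega$.
Theorem~\ref{t:helmholtz} and \eqref{e:korn} then give
\[
 \|D\alpha\|_\Omega+\|D^2\alpha\|_\Omega\lesssim\|\varphi\|_{H^1(\Omega)}
 \qquad\text{and}\qquad
 \|D^2\zeta\|_\Omega\lesssim\|D\zeta\|_\Omega\quad\text{for all }\zeta\in Z.
\]

\step{2} This step constructs $\beta_h\in Y_h$ with
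$\|D(\alpha-\beta_h)\|_\Omega\lesssim h\|\varphi\|_{H^1(\Omega)}$. Let $I$ be
the piecewise affine nodal interpolation and $\Pi_Z$ the projection onto $Z$
with respect to $(D\bullet,D\bullet)$. By Step~1, there exists $h_0\gtrsim1$
such that $\|D(\zeta-I\zeta)\|_\Omega\le\|D\zeta\|_\Omega/2$ for all
$\zeta\in Z$ and $h\le h_0$. If $h>h_0$, take $\beta_h=0$. Otherwise $\Pi_ZI$
is invertible on $Z$, and there exists $\zeta\in Z$ with
\[
 \Pi_ZI\zeta=\Pi_ZI\alpha=\Pi_Z(I\alpha-\alpha)
 \qquad\text{and}\qquad
 \|D\zeta\|_\Omega\le2\|D(\alpha-I\alpha)\|_\Omega .
\]
Let $\beta_h$ be $I(\alpha-\zeta)$ minus its mean. Then $\beta_h\in Y_h$ and
$\|D(\alpha-\beta_h)\|_\Omega\le4\|D(\alpha-I\alpha)\|_\Omega
\lesssim h\|D^2\alpha\|_\Omega$.

\step{3} Since $\sC Y_h\subseteq X_h$, \eqref{e:mixed} shows that $\sC\alpha_h$
is the $L^2$ projection of $\sC\alpha$ onto $\sC Y_h$. With the $L^2$
projection $\Pi_k$ onto $X_h$, it also shows
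\[
 D^mu-\sigma_h=(\varphi-\Pi_k\varphi)-\sC(\alpha-\alpha_h).
\]
Step~2 and the piecewise Poincar\'e inequality conclude the proof.
\end{proof}

\begin{thebibliography}{MMP98}

\bibitem[ADN59]{ADN59}
S.~Agmon, A.~Douglis, and L.~Nirenberg.
Estimates near the boundary for solutions of elliptic partial differential
equations satisfying general boundary conditions.~I.
{\em Comm. Pure Appl. Math.}, 12:623--727, 1959.

\bibitem[AK52]{AK52}
R.~D. Anderson and V.~L. Klee.
Convex functions and upper semi-continuous collections.
{\em Duke Math. J.}, 19:349--357, 1952.

\bibitem[AP98]{AP98}
V.~Adolfsson and J.~Pipher.
The inhomogeneous Dirichlet problem for $\Delta^2$ in Lipschitz domains.
{\em J. Funct. Anal.}, 159:137--190, 1998.

\bibitem[BR80]{BR80}
H.~Blum and R.~Rannacher.
On the boundary value problem of the biharmonic operator on domains with
angular corners.
{\em Math. Methods Appl. Sci.}, 2:556--581, 1980.

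\bibitem[CM10]{CM10}
M.~Costabel and A.~McIntosh.
On Bogovski\u{\i} and regularized Poincar\'e integral operators for de Rham
complexes on Lipschitz domains.
{\em Math. Z.}, 265:297--320, 2010.

\bibitem[CN13]{CN13}
J.~Cheeger and A.~Naber.
Lower bounds on Ricci curvature and quantitative behavior of singular sets.
{\em Invent. Math.}, 191:321--339, 2013.

\bibitem[Dau88]{Dau88}
M.~Dauge.
{\em Elliptic Boundary Value Problems on Corner Domains}.
Lecture Notes in Math. 1341. Springer, 1988.

\bibitem[Fed70]{Fed70}
H.~Federer.
The singular sets of area minimizing rectifiable currents with codimension one
and of area minimizing flat chains modulo two with arbitrary codimension.
{\em Bull. Amer. Math. Soc.}, 76:767--771, 1970.

\bibitem[Gal17]{Gal17}
D.~Gallistl.
Stable splitting of polyharmonic operators by generalized Stokes systems.
{\em Math. Comp.}, 86:2555--2577, 2017.

\bibitem[GGS10]{GGS10}
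F.~Gazzola, H.-C. Grunau, and G.~Sweers.
{\em Polyharmonic Boundary Value Problems}.
Lecture Notes in Math. 1991. Springer, 2010.

\bibitem[Gri85]{Gri85}
P.~Grisvard.
{\em Elliptic Problems in Nonsmooth Domains}.
Pitman, 1985.

\bibitem[HLW24]{HLW24}
J.~Hu, T.~Lin, and Q.~Wu.
A construction of $C^r$ conforming finite element spaces in any dimension.
{\em Found. Comput. Math.}, 24:1941--1977, 2024.

\bibitem[Kad64]{Kad64}
J.~Kadlec.
The regularity of the solution of the Poisson problem in a domain whose
boundary is similar to that of a convex domain.
{\em Czechoslovak Math. J.}, 14:386--393, 1964.

\bibitem[KM01]{KM01}
V.~Kozlov and V.~Maz'ya.
Boundary behavior of solutions to linear and nonlinear elliptic equations in
plane convex domains.
{\em Math. Res. Lett.}, 8:189--193, 2001.

\bibitem[KMR01]{KMR01}
V.~A. Kozlov, V.~G. Maz'ya, and J.~Rossmann.
{\em Spectral Problems Associated with Corner Singularities of Solutions to
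Elliptic Equations}.
American Mathematical Society, 2001.

\bibitem[Kon67]{Kon67}
V.~A. Kondrat'ev.
Boundary value problems for elliptic equations in domains with conical or
angular points.
{\em Trudy Moskov. Mat. Ob\v{s}\v{c}.}, 16:209--292, 1967.

\bibitem[MM08]{MM08}
S.~Mayboroda and V.~Maz'ya.
Boundedness of the Hessian of a biharmonic function in a convex domain.
{\em Comm. Partial Differential Equations}, 33:1439--1454, 2008.

\bibitem[MMP98]{MMP98}
M.~Marcus, V.~J. Mizel, and Y.~Pinchover.
On the best constant for Hardy's inequality in $\R^n$.
{\em Trans. Amer. Math. Soc.}, 350:3237--3255, 1998.

\bibitem[PV95]{PV95}
J.~Pipher and G.~C. Verchota.
Dilation invariant estimates and the boundary G\aa rding inequality for higher
order elliptic operators.
{\em Ann. of Math.}, 142:1--38, 1995.

\bibitem[Sav98]{Sav98}
G.~Savar\'e.
Regularity results for elliptic equations in Lipschitz domains.
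{\em J. Funct. Anal.}, 152:176--201, 1998.

\bibitem[Sch16]{Sch16}
M.~Schedensack.
A new discretization for $m$th-Laplace equations with arbitrary polynomial
degrees.
{\em SIAM J. Numer. Anal.}, 54:2138--2162, 2016. arXiv:1512.06513.

\bibitem[Schn14]{Schn14}
R.~Schneider.
{\em Convex Bodies: The Brunn--Minkowski Theory}.
Cambridge University Press, second edition, 2014.

\bibitem[Sim97]{Sim97}
L.~Simon.
Schauder estimates by scaling.
{\em Calc. Var. Partial Differential Equations}, 5:391--407, 1997.

\bibitem[Smi70]{Smi70}
K.~T. Smith.
Formulas to represent functions by their derivatives.
{\em Math. Ann.}, 188:53--77, 1970.

\bibitem[WX13]{WX13}
M.~Wang and J.~Xu.
Minimal finite element spaces for $2m$-th-order partial differential equations
in $\R^n$.
{\em Math. Comp.}, 82:25--43, 2013.

\bibitem[\v{Z}en70]{Zen70}
A.~\v{Z}en\'{\i}\v{s}ek.
Interpolation polynomials on the triangle.
{\em Numer. Math.}, 15:283--296, 1970.

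\end{thebibliography}
\end{document}
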